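\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf{1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Dimension inequalities and the Moonshine VOA]{Two dimension inequalities for vertex operator algebras and a characterization of the Moonshine vertex operator algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we characterize the Moonshine vertex operator algebra (VOA) $V^\natural$ by the dimensions of a few homogeneous subspaces. Let $V$ be a simple VOA of CFT-type with $V_1=0$. If its central charge is not one of fourteen rational numbers less than $1$, we show that $\dim V_7\ge\dim V_5+\dim V_2\dim V_3$, with equality only for $V^\natural$. If $V$ is unitary of central charge at most $24$, we show that $\dim V_2\le196884$, again with equality only for $V^\natural$. In both cases we prove that equality forces $V$ to be rational, $C_2$-cofinite and holomorphic of central charge $24$, and then apply the recent uniqueness theorem of Dong, Jiang, Jing and Ren. As a consequence, $V^\natural$ is the only simple VOA of central charge $24$ with character $j-744$.
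\end{abstract}

\maketitle

\section{Introduction}

The Moonshine vertex operator algebra (VOA) $V^\natural$ was obtained in \cite{FLM} as a $\Z_2$-orbifold of the Leech lattice VOA. It has central charge $24$, and its character is
\[
J=j-744=q^{-1}+196884q+21493760q^2+\cdots .
\]
Frenkel, Lepowsky and Meurman conjectured that $V^\natural$ is the only VOA of central charge $24$ which has no vectors of weight one and is its own only irreducible module.

Chen, Lam and Shimakura \cite{CLS} proved that the $\Z_3$-orbifold $V^\sharp$ of the Leech lattice VOA is isomorphic to $V^\natural$. They did so by characterizing $V^\natural$ among $C_2$-cofinite holomorphic VOAs through a unitary structure, an action of the Monster and an Ising vector, using \cite{DGL}. Other cyclic orbifolds were identified in \cite{ALY,Ca}, and it was shown in \cite{ALY} that two orthogonal Ising vectors suffice. Recently, Dong, Jiang, Jing and Ren \cite{DJJR} proved that every strongly rational holomorphic VOA of central charge $24$ with $V_1=0$ is isomorphic to $V^\natural$. They also treat $C_2$-cofinite VOAs with a unique irreducible module.

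All of these results assume $C_2$-cofiniteness and a condition on the modules. Miyamoto \cite{Mi} states the uniqueness conjecture in a form with neither assumption: a VOA of central charge $24$ with a non-degenerate invariant form and character $J$ should be isomorphic to $V^\natural$. He proved that such a VOA is $C_2$-cofinite.

In this article, we show that a single relation among four dimensions is enough, and that even the central charge need not be prescribed. Let $\mathcal E$ be the set of fourteen rational numbers, all less than $1$, given in \eqref{Eq:E}.

\begin{thm}\label{Thm:main}
Let $V$ be a simple VOA of CFT-type with $V_1=0$ whose central charge is not in $\mathcal E$. Then
\begin{equation}\label{Eq:main}
\dim V_7\ \ge\ \dim V_5+\dim V_2\cdot\dim V_3 .
\end{equation}
Equality holds if and only if $V$ is isomorphic to $V^\natural$.
\end{thm}

For $V^\natural$, the equality reads
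\begin{equation}\label{Eq:num}
4252023300096=20245856256+196884\cdot21493760 .
\end{equation}
For a unitary VOA, one dimension is enough.

\begin{thm}\label{Thm:uni}
Let $V$ be a simple unitary VOA with $V_1=0$ whose central charge is at most $24$. Then $\dim V_2\le196884$. Equality holds if and only if $V$ is isomorphic to $V^\natural$.
\end{thm}

This is an analogue of the bound $196560$ for the kissing number in dimension $24$, and of the uniqueness of the configuration attaining it \cite[Chapters 13 and 14]{CS}. Theorem \ref{Thm:main} also settles the conjecture as stated in \cite{Mi}.

\begin{cor}\label{Cor:J}
A VOA of central charge $24$ with a non-degenerate invariant bilinear form and character $J$ is isomorphic to $V^\natural$.
\end{cor}

We use the theorem of \cite{DJJR}, whose proof is computer-assisted, only in the last step. Without it, our arguments prove Theorems \ref{Thm:main} and \ref{Thm:uni} with ``isomorphic to $V^\natural$'' replaced by ``strongly rational and holomorphic of central charge $24$''. We do not settle the conjecture of \cite{FLM} in the form that assumes only the uniqueness of the irreducible module; see Remark \ref{Rem:open}.

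\medskip

We now outline the proofs. Let $P_k$ be the space of primary vectors of weight $k$.

First, we derive from the Borcherds identity some linear relations among the primary components of products in $P_2\otimes P_2$ and $P_2\otimes P_3$. They show that a certain map
\[
\Phi:(P_2\otimes P_2)\oplus(P_2\otimes P_3)\longrightarrow
\C\oplus(P_2\oplus P_3\oplus P_4)^{\oplus2}\oplus P_5\oplus P_6\oplus P_7
\]
is injective, and this is the inequality \eqref{Eq:main}. If $\Phi$ is bijective, then the Casimir vector of weight $6$ built from $P_2$ lies in the Virasoro subVOA. In addition, one coefficient of the relations must vanish, which forces $c=24$. In the unitary case, one of the relations is a sum of squares, and it gives the bound for $\dim V_2$ and the same condition on the Casimir vector.

Next, we turn this condition into a differential equation for characters. It shows that $V$ has character $J$ and no other irreducible module. Finally, we use the surjectivity of $\Phi$ to prove that $V$ is $C_2$-cofinite and rational.

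Several ingredients come from earlier work. The relation \eqref{Eq:num} is one of the replication formulas for $J$, and it reflects the generation of the root space of degree $(2,3)$ of the Monster Lie algebra \cite{Bo,Ju}. Miyamoto \cite{Mi} used this root space to analyze the primary components of the same products for VOAs with character $J$. The map $\Phi$ is modelled on that Lie bracket, although we use neither the Lie algebra nor the no-ghost theorem. The condition on Casimir vectors, and the formula for $\dim V_2$ which it implies, were studied by Matsuo \cite{Ma}, H\"ohn \cite{Ho} and Tuite \cite{Tu}. Its use to obtain a differential equation and generators is due to Tuite and Van \cite{Tu,TV}; we include the short arguments that we need.

\begin{center}
{\bf Notations}

\smallskip
\begin{small}
\begin{tabular}{ll}
$c$& the central charge of $V$.\\
$\la\cdot,\cdot\ra$& the invariant form with $\la\1,\1\ra=1$, extended to tensor products.\\
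$f^*$& the adjoint of a linear map $f$ with respect to these forms.\\
$o(v)$& the mode of $v$ which preserves weights.\\
$P_k$, $p_k$& the space of primary vectors of weight $k$, and its dimension.\\
$Q_j$& the space of quasi-primary vectors of weight $j$.\\
$\pi_k$, $\sigma_k$& the $P_k$-components of products in $P_2\otimes P_2$ and in $P_2\otimes P_3$.\\
$\Omega$& the tensor $\sum_i a^i\otimes a^i$, where $\{a^i\}$ is an orthonormal basis of $P_2$.\\
$(x)_i$& the rising factorial $x(x+1)\cdots(x+i-1)$.
\end{tabular}
\end{small}
\end{center}

\section{Preliminary}

In this section, we fix our conventions and recall the facts needed later.

\subsection{Vertex operator algebras}
All VOAs are over $\C$; see \cite{FLM,FHL} for the basic notions. We write $Y(a,z)=\sum_n a_nz^{-n-1}$ and use the Borcherds identity in the form
\begin{equation}\label{Eq:Bor}
\sum_{i\ge0}\binom mi(a_{r+i}b)_{m+n-i}
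=\sum_{i\ge0}(-1)^i\binom ri\bigl(a_{m+r-i}b_{n+i}-(-1)^rb_{n+r-i}a_{m+i}\bigr).
\end{equation}
A VOA is \emph{rational} if its admissible modules are completely reducible. It is \emph{strongly rational} if it is simple, self-dual, rational, $C_2$-cofinite and of CFT-type. A rational VOA is \emph{holomorphic} if it is its only irreducible module.

\begin{thm}[{\cite[Theorem 1.1]{DJJR}}]\label{Thm:DJJR}
A strongly rational holomorphic VOA of central charge $24$ with $V_1=0$ is isomorphic to $V^\natural$.
\end{thm}

From now on, $V$ is a simple VOA of CFT-type with $V_1=0$. By \cite{Li}, it has a unique invariant bilinear form with $\la\1,\1\ra=1$. This form is symmetric and non-degenerate, and $L(n)^*=L(-n)$. If $V$ is unitary in the sense of \cite{DL}, then the form is positive-definite on a real form of $V$ containing the conformal vector $\omega$.

We also recall from \cite{Li} that if $w$ is a vector of a $V$-module and $L(-1)w=0$, then $v\mapsto v_{-1}w$ is a module homomorphism. Hence such a vector $w\ne0$ generates a copy of $V$.

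\subsection{Primary vectors}
Set
\begin{equation}\label{Eq:E}
\mathcal E=\bigl\{0,\tfrac12,\tfrac45,\tfrac{34}{35},-2,-\tfrac{22}5,-\tfrac{44}5,-\tfrac{68}7,-\tfrac{66}5,-15,-\tfrac{114}7,-23,-24,-\tfrac{350}{11}\bigr\}.
\end{equation}
By the Kac determinant formula \cite{KRR}, the elements other than $-66/5$ are the values of $c$ at which the Virasoro vacuum module, or a Verma module of highest weight $2,\dots,6$, has a degenerate form in some weight at most $7$. The value $-66/5$ arises in Proposition \ref{Prop:rel}. Until the end of Section 5, we assume that $c\notin\mathcal E$.

\begin{lem}\label{Lem:dec}
In weights at most $7$, the space $V$ is the orthogonal direct sum of the Virasoro vacuum module and the spaces $M(c,k)\otimes P_k$, $2\le k\le7$, where $M(c,k)$ is the Verma module. The form is non-degenerate on each $P_k$, and
\begin{equation}\label{Eq:count}
\begin{split}
&\dim V_7-\dim V_5-\dim V_2\dim V_3\\
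&\qquad=1+2(p_2+p_3+p_4)+p_5+p_6+p_7-p_2^2-p_2p_3 .
\end{split}
\end{equation}
\end{lem}

\begin{proof}
We use induction on the weight $n\le7$. Since $c\notin\mathcal E$, the descendants in $V_n$ of primary vectors of smaller weight form a non-degenerate subspace of the stated shape. Its orthogonal complement is $P_n$. This proves the decomposition. It gives $\dim V_2=1+p_2$, $\dim V_3=1+p_2+p_3$ and
\begin{align*}
\dim V_5&=2+3p_2+2p_3+p_4+p_5,\\
\dim V_7&=4+7p_2+5p_3+3p_4+2p_5+p_6+p_7 ,
\end{align*}
and \eqref{Eq:count} follows.
\end{proof}

\subsection{Trace functions}
Let $U$ be a VOA, and let $M$ be an ordinary $U$-module whose weights are congruent modulo $\Z$. Set $Z_M(v)=\tr_M o(v)q^{L(0)-c/24}$. Zhu \cite{Zh} defined a second VOA structure on $U$, isomorphic to the first, with modes $u[n]$ and $L[n]$. Let $E_{2l}$ be the Eisenstein series with constant term $1$, and let $\partial=q\frac{d}{dq}-\frac{k}{12}E_2$ be the Serre derivative in weight $k$. For $v$ of $L[0]$-weight $k$, Zhu's recursion formulas give
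\begin{equation}\label{Eq:Zhu}
\begin{split}
Z_M(u[-2]v)&=\sum_{l\ge2}\gamma_lE_{2l}\,Z_M(u[2l-2]v),\\
Z_M(L[-2]v)&=\partial Z_M(v)+\sum_{l\ge2}\gamma'_lE_{2l}\,Z_M(L[2l-2]v),
\end{split}
\end{equation}
with absolute constants $\gamma_l,\gamma_l'$. These are identities of formal $q$-series, and they require neither rationality nor $C_2$-cofiniteness.

\section{Products of primary vectors}

In this section, we prove the linear relations on which both inequalities depend.

\subsection{Components of products}\label{Sec:comp}
Let $h\in\{2,3\}$. For $g=a\otimes b\in P_2\otimes P_h$, set $z_n(g)=a_{h+1-n}b\in V_n$, and extend linearly in $g$. Since $a$ and $b$ are primary,
\begin{equation}\label{Eq:Ward}
L(m)z_n(g)=(m+n-h)z_{n-m}(g)\qquad(m\ge1).
\end{equation}
Let $\xi_j(g)$ be the orthogonal projection of $z_j(g)$ to $Q_j$, and let $\pi^h_k(g)$ be that of $z_k(g)$ to $P_k$. We write $\pi_k=\pi_k^2$ and $\sigma_k=\pi_k^3$. Then $\pi_0(a\otimes b)=\la a,b\ra\1$ and $\sigma_0=0$. For $h=2$, skew symmetry shows that $\xi_j$ and $\pi_j$ vanish on antisymmetric tensors if $j$ is even, and on symmetric tensors if $j$ is odd.

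The case $m=1$ of \eqref{Eq:Ward} gives, for $n\ge2$,
\begin{equation}\label{Eq:sl2}
z_n(g)=\sum_{j=2}^n\frac{(j+2-h)_{n-j}}{(n-j)!\,(2j)_{n-j}}\,L(-1)^{n-j}\xi_j(g).
\end{equation}
By skew symmetry and invariance, for $w\in Q_j$, $x\in P_2$ and $y\in P_h$,
\begin{equation}\label{Eq:three}
\la w_{j+1-h}x,y\ra=(-1)^{j+h}\la w,\xi_j(x\otimes y)\ra .
\end{equation}

Next we pass from quasi-primary to primary components. Let $k\le j\le7$. Choose a basis $\{X_i\}$ of the quasi-primary vectors of weight $j$ in $M(c,k)$, or in the vacuum module if $k=0$. We regard the $X_i$ as polynomials in the operators $L(-n)$, and we let $G$ be their Gram matrix. By \eqref{Eq:Ward}, there is a vector $\phi^h=(\phi^h_i)$ of constants such that
\[
\la X_iw,z_j(g)\ra=\phi_i^h\la w,\pi^h_k g\ra\qquad(w\in P_k).
\]
Hence the part of $\xi_j(g)$ generated by $P_k$ is $\sum_i(G^{-1}\phi^h)_iX_i\pi_k^hg$. For $g\in P_2\otimes P_h$ and $g'\in P_2\otimes P_{h'}$, we obtain
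\begin{equation}\label{Eq:rho}
\la\xi_j(g),\xi_j(g')\ra=\sum_{k\le j}\rho^{hh'}_{k,j}\la\pi^h_kg,\pi^{h'}_kg'\ra,
\qquad\rho^{hh'}_{k,j}=(\phi^h)^TG^{-1}\phi^{h'} .
\end{equation}
Clearly $\rho^{hh'}_{k,k}=1$. We list the other cases that we need. Each entry is read off from the Virasoro relations and \eqref{Eq:Ward}. Set
\[
\delta_0=(2c-1)(5c+22)(7c+68),\qquad \delta_2=(5c+44)(c+15)(35c-34).
\]

\begin{enumerate}[(i)]
\item For $j=k+2$, take $X_1=L(-2)-\frac{3}{4k+2}L(-1)^2$. Then
\[
G=\frac c2+\frac{k(8k-5)}{2k+1},\qquad\phi^2=\frac{k^2+7k+4}{4k+2},\qquad\phi^3=\frac{k^2+9k+2}{4k+2}.
\]
\item For $(k,j)=(0,4)$, take $X_1=5L(-2)^2-3L(-4)$. Then $G=\frac52c(5c+22)$ and $\phi^2=22$.
\item For $(k,j)=(0,6)$, take
\begin{align*}
X_1&=-20L(-6)-56L(-4)L(-2)+35L(-3)^2,\\
X_2&=-30L(-6)-63L(-4)L(-2)+35L(-2)^3 .
\end{align*}
Then $\phi^2=(-116,372)$ and
\[
G=c\begin{pmatrix}252(70c+29)&-23436\\-23436&\frac{21}4(175c^2+2310c+5288)\end{pmatrix},
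\]
with $\det G=231525\,c^2\delta_0$.
\item For $(k,j)=(2,6)$, take
\begin{align*}
X_1&=6L(-4)-15L(-3)L(-1)+10L(-2)^2,\\
X_2&=-56L(-4)+70L(-3)L(-1)-28L(-2)L(-1)^2+3L(-1)^4 .
\end{align*}
Then $\phi^2=(78,-116)$, $\phi^3=(102,-180)$ and
\[
G=\begin{pmatrix}50c^2+4340c+18696&-252(60c+156)\\-252(60c+156)&252(280c+232)\end{pmatrix},
\]
with $\det G=20160\,\delta_2$.
\end{enumerate}
These data give
\begin{equation}\label{Eq:values}
\begin{gathered}
\rho^{22}_{0,2}=\frac8c,\qquad\rho^{22}_{0,4}=\frac{968}{5c(5c+22)},\qquad
\rho^{22}_{0,6}=\frac{3364c^2+708648c-173536}{63\,c\,\delta_0},\\
\rho^{22}_{2,4}=\frac{242}{5(5c+44)},\qquad
\rho^{22}_{2,6}=\frac{4205c^2+1337966c-650760}{126\,\delta_2},\\
\rho^{32}_{2,4}=\frac{264}{5(5c+44)},\qquad
\rho^{32}_{2,6}=\frac{725c^2+181118c-112200}{14\,\delta_2},\\
\rho^{22}_{4,6}=\frac{128}{9(c+24)},\qquad\rho^{22}_{5,7}=\frac{2048}{11(11c+350)} .
\end{gathered}
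\end{equation}

\subsection{Relations among the components}

\begin{prop}\label{Prop:rel}
There are constants $\lambda_k,\mu_k,\nu_k$, depending only on $c$, such that
\begin{gather}
\id_{P_2\otimes P_2}=\sum_{k\in\{0,2,3,4,6,7\}}\lambda_k\pi_k^*\pi_k,\qquad
\id_{P_2\otimes P_3}=\sum_{k=2}^7\mu_k\sigma_k^*\sigma_k,\label{Eq:R1}\\
\pi_6^*\sigma_6+\nu_4\pi_4^*\sigma_4+\nu_2\pi_2^*\sigma_2=0,\qquad
\pi_7^*\sigma_7+\nu_5\pi_5^*\sigma_5+\nu_3\pi_3^*\sigma_3=0.\label{Eq:R2}
\end{gather}
Moreover,
\begin{gather*}
\lambda_0=\frac{2(c^2-55c+748)}{\delta_0},\qquad
\lambda_2=\frac{c(5c^2-572c+11220)}{8\,\delta_2},\\
\lambda_4=\frac{40-c}{18(c+24)},\qquad\lambda_6=\frac14,\qquad
\nu_2=\frac{3c(c-24)(5c-142)}{2\,\delta_2}.
\end{gather*}
\end{prop}

\begin{proof}
For $g=a\otimes b\in P_2\otimes P_h$, set
\[
\Theta_N(g)=o\bigl(z_N(g)+2z_{N-1}(g)+z_{N-2}(g)\bigr).
\]
This is the left side of \eqref{Eq:Bor} for $(m,r,n)=(2,h+1-N,N-3)$. Let $x\in P_2$. Since $V_1=0$, we have $a_ix=\delta_{i,3}\la a,x\ra\1$ for $i\ge2$. The same holds for $b$ if $h=2$, while $b_ix=0$ for $i\ge3$ if $h=3$. Hence \eqref{Eq:Bor} gives, for $h=2$,
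\begin{equation}\label{Eq:T2}
\begin{split}
\Theta_5(g)x&=2\la b,x\ra a-2\la a,x\ra b,\\
\Theta_6(g)x&=\la b,x\ra a+3\la a,x\ra b,\\
\Theta_7(g)x&=-4\la a,x\ra b,
\end{split}
\end{equation}
and, for $h=3$,
\begin{equation}\label{Eq:T3}
\Theta_6(g)x=\Theta_7(g)x=0 .
\end{equation}
On the other hand, $o(L(-1)^iw)=(-1)^i(j)_i\,o(w)$ for $w\in V_j$. By \eqref{Eq:sl2} and \eqref{Eq:three}, for $x,y\in P_2$,
\begin{equation}\label{Eq:pair}
\la\Theta_N(g)x,y\ra=\sum_{j=2}^N(-1)^je^h_{N,j}\la\xi_j(g),\xi_j(x\otimes y)\ra .
\end{equation}
Here $e^h_{N,j}=f_{N-j}+2f_{N-j-1}+f_{N-j-2}$, where
\[
f_i=(-1)^i\frac{(j+2-h)_i\,(j)_i}{i!\,(2j)_i}\quad(i\ge0),\qquad f_i=0\quad(i<0).
\]
In particular,
\[
e^h_{N,N}=1,\quad e^2_{6,2}=\tfrac1{70},\quad e^2_{6,4}=-\tfrac29,\quad e^2_{7,5}=\tfrac1{11},\quad e^3_{6,2}=\tfrac3{70},\quad e^3_{6,4}=-\tfrac13 .
\]

Let $s,s'\in P_2\otimes P_2$ be symmetric. The case $N=6$ of \eqref{Eq:T2} and \eqref{Eq:pair} gives
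\[
4\la s,s'\ra=\tfrac1{70}\la\xi_2s,\xi_2s'\ra-\tfrac29\la\xi_4s,\xi_4s'\ra+\la\xi_6s,\xi_6s'\ra .
\]
By \eqref{Eq:rho}, this is the first identity of \eqref{Eq:R1} on symmetric tensors, with
\[
4\lambda_k=\tfrac1{70}\rho^{22}_{k,2}-\tfrac29\rho^{22}_{k,4}+\rho^{22}_{k,6}\qquad(k=0,2,4,6),
\]
where $\rho^{22}_{k,j}=0$ for $k>j$. Substituting \eqref{Eq:values}, we obtain the stated values.

Let $s,s'$ be antisymmetric. The cases $N=5$ and $N=7$ give, up to constant multiples of $\la\pi_3s,\pi_3s'\ra$,
\begin{align*}
4\la s,s'\ra&\equiv\la\pi_5s,\pi_5s'\ra,\\
4\la s,s'\ra&\equiv\bigl(\tfrac1{11}+\rho^{22}_{5,7}\bigr)\la\pi_5s,\pi_5s'\ra+\la\pi_7s,\pi_7s'\ra .
\end{align*}
We have $1-\frac1{11}-\rho^{22}_{5,7}=\frac{10c+132}{11c+350}$, which is non-zero because $c\ne-66/5$. Eliminating $\pi_5$, we obtain the first identity of \eqref{Eq:R1} on antisymmetric tensors.

Now let $h=3$. In \eqref{Eq:pair}, replace $x\otimes y$ by a symmetric tensor for $N=6$ and by an antisymmetric tensor for $N=7$. Then \eqref{Eq:T3} and \eqref{Eq:rho} give the two identities \eqref{Eq:R2}, with
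\[
\nu_2=\tfrac3{70}-\tfrac13\rho^{32}_{2,4}+\rho^{32}_{2,6}.
\]
The stated value again follows from \eqref{Eq:values}.

Finally, \eqref{Eq:Bor} with $h=3$ and $(m,r,n)=(2,-3,3)$ gives
\[
\bigl(z_7(g)_5+2z_6(g)_4+z_5(g)_3\bigr)x=3\la a,x\ra b .
\]
Pairing with $y\in P_3$ and using \eqref{Eq:sl2}, \eqref{Eq:three} and \eqref{Eq:rho}, we obtain the second identity of \eqref{Eq:R1}.
\end{proof}

\section{Dimension inequalities}

In this section, we prove the two inequalities. We also show that their equality cases lead to the following condition:
\begin{equation}\tag{C}
c=24,\qquad P_2\ne0,\qquad\pi_2\Omega=\pi_4\Omega=\pi_6\Omega=0 .
\end{equation}
Note that $\Omega=\pi_0^*\1$ and $\pi_0\Omega=p_2\1$.

\subsection{The inequality in weight $7$}
For $s\in P_2\otimes P_2$ and $t\in P_2\otimes P_3$, we define
\[
\Phi(s,t)=(x_0,x_2,x_3,x_4;\ y_2,y_3,y_4,y_5;\ w_6,w_7)
\]
by $x_k=\pi_ks$, $y_k=\sigma_kt$ and $w_k=\pi_ks+\sigma_kt$. Each coordinate with index $k$ lies in $P_k$.

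\begin{prop}\label{Prop:inj}
The map $\Phi$ is injective. Hence \eqref{Eq:main} holds, with equality if and only if $\Phi$ is bijective.
\end{prop}

\begin{proof}
Substitute $\pi_ks=w_k-\sigma_kt$ $(k=6,7)$ in the first identity of \eqref{Eq:R1}. By \eqref{Eq:R2}, we obtain
\begin{equation}\label{Eq:inv}
\begin{split}
s=\sum_{k\in\{0,2,3,4\}}\lambda_k\pi_k^*x_k
&+\lambda_6(\pi_6^*w_6+\nu_2\pi_2^*y_2+\nu_4\pi_4^*y_4)\\
&+\lambda_7(\pi_7^*w_7+\nu_3\pi_3^*y_3+\nu_5\pi_5^*y_5).
\end{split}
\end{equation}
If $\Phi(s,t)=0$, then $s=0$. It follows that $\sigma_kt=0$ for $2\le k\le7$, and $t=0$ by the second identity of \eqref{Eq:R1}. The remaining assertion holds because \eqref{Eq:count} is the dimension of the target of $\Phi$ minus that of its source.
\end{proof}

\begin{prop}\label{Prop:eq}
If equality holds in \eqref{Eq:main}, then $V$ satisfies {\rm(C)}.
\end{prop}

\begin{proof}
Since $\Phi$ is bijective, we may prescribe the coordinates of $\Phi(s,t)$ freely. We do so three times.

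First, let $x_0=\1$ and let the other coordinates be zero. Then $s=\lambda_0\Omega$ by \eqref{Eq:inv}. From $\pi_0s=\1$ and $\pi_2s=\pi_4s=0$, we obtain
\[
\lambda_0p_2=1,\qquad\pi_2\Omega=\pi_4\Omega=0 .
\]
In particular, $P_2\ne0$. Since $s$ is symmetric, $\sigma_7t=-\pi_7s=0$. By \eqref{Eq:R1} and the adjoint of the first identity of \eqref{Eq:R2},
\[
t=\mu_6\sigma_6^*\sigma_6t=-\mu_6\sigma_6^*\pi_6s
=\mu_6(\nu_4\sigma_4^*\pi_4s+\nu_2\sigma_2^*\pi_2s)=0 .
\]
Hence $\pi_6s=-\sigma_6t=0$, and so $\pi_6\Omega=0$.

Next, fix $0\ne v\in P_2$. Let $x_2=v$ and let the other coordinates be zero. Then $s=\lambda_2\pi_2^*v$ and $\pi_2s=v$, so $\pi_2\pi_2^*v\ne0$.

Finally, let $y_2=v$ and let the other coordinates be zero. Then $s=\frac14\nu_2\pi_2^*v$ and $\pi_2s=0$. Hence $\nu_2=0$. Since $c\ne0$, we have $c=24$ or $c=142/5$. In the second case $\lambda_0<0$, which contradicts $\lambda_0p_2=1$. Therefore $c=24$.
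\end{proof}

\subsection{The inequality for unitary VOAs}

\begin{prop}\label{Prop:uni}
Assume that $V$ is unitary and $1\le c\le24$. Then
\begin{equation}\label{Eq:bound}
\dim V_2\le1+\frac{(2c-1)(5c+22)(7c+68)}{2(c^2-55c+748)}\le196884 .
\end{equation}
If $\dim V_2=196884$, then $V$ satisfies {\rm(C)}.
\end{prop}

\begin{proof}
Choose the orthonormal basis defining $\Omega$ in the positive-definite real form of $V$. The vectors $\pi_k\Omega$ then lie in this real form. By \eqref{Eq:R1},
\[
p_2=\la\Omega,\Omega\ra=\lambda_0p_2^2+\sum_{k=2,4,6}\lambda_k\la\pi_k\Omega,\pi_k\Omega\ra .
\]
On the interval $[1,24]$, the polynomials $c^2-55c+748$ and $5c^2-572c+11220$ are decreasing, with values $4$ and $372$ at $c=24$. Hence $\lambda_0,\lambda_2,\lambda_4,\lambda_6$ are positive. It follows that $p_2\le1/\lambda_0$, and that equality implies $\pi_2\Omega=\pi_4\Omega=\pi_6\Omega=0$. The function $1/\lambda_0$ is strictly increasing on $[1,24]$, and its value at $c=24$ is $196883$. This proves both assertions.
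\end{proof}

\begin{rmk}
The first bound in \eqref{Eq:bound} equals $156$, $2296$ and $96256$ for $c=8$, $16$ and $47/2$. It is attained by $V_{\sqrt2E_8}^+$, $V_{BW_{16}}^+$ and the Baby Monster VOA, respectively (cf.\ \cite{Ho}).
\end{rmk}

\section{Rationality and $C_2$-cofiniteness}

In this section, we assume that $V$ satisfies (C), and we prove that $V$ is strongly rational and holomorphic.

\subsection{Characters and irreducible modules}
Since $\Omega$ is symmetric, (C) implies $\pi_k\Omega=0$ for $2\le k\le6$. By Section \ref{Sec:comp}, the vectors $z_n(\Omega)$, $n\le6$, lie in the Virasoro subVOA. In case (iii) of that section, $(G^{-1}\phi^2)_2=992/(35\delta_0)$. Hence
\begin{equation}\label{Eq:Cas}
\sum_ia^i_{-3}a^i\in\frac{992\,p_2}{\delta_0}L(-2)^3\1+\sum_{n\ge3}\sum_{u}\C\,L(-n)u,
\end{equation}
where $u$ runs over the vectors of weight $6-n$ in the Virasoro subVOA. The coefficient of $L(-2)^3\1$ is non-zero.

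\begin{lem}[cf.\ \cite{Tu,TV}]\label{Lem:MLDE}
Let $U$ be a subVOA of $V$ containing $V_2$, and let $M$ be an ordinary $U$-module whose weights are congruent modulo $\Z$. Then $Z=Z_M(\1)$ satisfies
\begin{equation}\label{Eq:MLDE}
\partial^3Z-\tfrac{290}{279}E_4\,\partial Z+\tfrac{16}{31}E_6Z=0 .
\end{equation}
If $M\ne0$, then $Z$ is a multiple of $J$.
\end{lem}

\begin{proof}
We transport \eqref{Eq:Cas} to Zhu's second VOA structure on $U$ and apply $Z_M$. Since $a[-3]a=\frac12(L[-1]a)[-2]a$, the first formula of \eqref{Eq:Zhu} reduces the left side to the traces of the vectors corresponding to $z_2(\Omega)\in\C\omega$ and $z_0(\Omega)\in\C\1$. The result lies in $\C E_4\partial Z+\C E_6Z$. The same holds for each term $L[-n]u$ with $n\ge3$. By the second formula of \eqref{Eq:Zhu}, the trace of $L[-2]^3\1$ is congruent to $\partial^3Z$ modulo this space. Hence
\[
\partial^3Z+\alpha E_4\partial Z+\beta E_6Z=0,
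\]
with constants $\alpha,\beta$ independent of $U$ and $M$.

Write $Z=q^r(d_0+d_1q+\cdots)$ with $d_0\ne0$. The first two coefficients of the equation give $F_0(r)=0$ and $F_0(r+1)d_1+F_1(r)d_0=0$, where
\begin{align*}
F_0(r)&=r(r-\tfrac16)(r-\tfrac13)+\alpha r+\beta,\\
F_1(r)&=12r^2+(\tfrac43+240\alpha)r-504\beta .
\end{align*}
For $M=V$, we have $r=-1$ and $d_1=0$. Hence $F_0(-1)=F_1(-1)=0$, which gives $\alpha=-290/279$ and $\beta=16/31$. This proves \eqref{Eq:MLDE}, and
\[
F_0(r)=(r+1)\bigl(r^2-\tfrac32r+\tfrac{16}{31}\bigr),\qquad F_1(r)=\tfrac{12}{31}(r+1)(31r-672).
\]

The quadratic factor of $F_0$ has discriminant $23/124$, so its roots are irrational. If $r$ were one of them, then
\[
\frac{d_1}{d_0}=-\frac{F_1(r)}{F_0(r+1)}=\frac{12(1189r+1376)}{403r-126}
\]
would be irrational, which is impossible for a ratio of dimensions. Hence $r=-1$. Since $F_0$ has no other integral root, $Z$ is determined by $d_0$. Ramanujan's identities give $E_4\partial j=-E_6j$ and $\partial^3j=(384-\frac{14}9j)E_6$. Thus $J$ satisfies \eqref{Eq:MLDE}, and $Z=d_0J$.
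\end{proof}

\begin{prop}\label{Prop:irr}
The character of $V$ is $J$, and the map $\Phi$ is bijective. Every irreducible ordinary $V$-module is isomorphic to $V$.
\end{prop}

\begin{proof}
The character is $J$ by Lemma \ref{Lem:MLDE}, so $\Phi$ is bijective by \eqref{Eq:num} and Proposition \ref{Prop:inj}. Let $M$ be an irreducible ordinary module. By the same lemma, $M_0\ne0$ and $M_1=0$. Hence $L(-1)M_0=0$, and $M\cong V$.
\end{proof}

\subsection{Finiteness}
Since $V$ has character $J$, the next proposition also follows from \cite[Theorem 1]{Mi}. We deduce it directly from the surjectivity of $\Phi$.

\begin{prop}\label{Prop:C2}
The VOA $V$ is $C_2$-cofinite.
\end{prop}

\begin{proof}
We call $b^1_{n_1}\cdots b^l_{n_l}\1$, with $b^i\in V_2\cup V_3$, a \emph{word} of \emph{degree} $\sum_i\wt b^i$. We call it \emph{negative} if all $n_i<0$. The span of all words is the subVOA generated by $V_2$ and $V_3$. It has character $J$ by Lemma \ref{Lem:MLDE}, so it equals $V$.

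Let $N$ be the span of the negative words. It contains $V_n$ for $n\le3$, and it is stable under $L(-n)$ for $n\ge1$. Since $\Phi$ is surjective, $P_4=\pi_4(P_2\otimes P_2)$ and $P_5=\sigma_5(P_2\otimes P_3)$. Thus, modulo Virasoro descendants of vectors of smaller weight, $V_4$ and $V_5$ are spanned by vectors $a_{-1}b$ with $a\in P_2$ and $b\in P_2\cup P_3$. Hence $V_n\subset N$ for $n\le5$.

Let $a,b\in V_2\cup V_3$ and $i\ge0$. Then $a_ib$ has weight less than $\wt a+\wt b\le6$. The degree of a negative word is at most its weight, so $a_ib$ is a combination of words of degree less than $\wt a+\wt b$. By the commutator and iterate formulas, interchanging two adjacent modes in a word therefore changes it by words of smaller degree. Moving non-negative modes to the right and using induction on the degree, we obtain $V=N$.

It follows that the graded commutative algebra $R=V/C_2(V)$ is generated by the finite-dimensional spaces $R_2$ and $R_3$. Let $\bar\omega$ be the image of $\omega$. By \eqref{Eq:Cas}, we have $\bar\omega^3=0$. By the surjectivity of $\Phi$ again, $V_6$ is spanned, modulo Virasoro descendants, by the vectors $z_6(g)$. These are sums of vectors $a_{-3}b$ and $a_{-2}b$, and hence lie in $C_2(V)$. Since $L(-n)V\subset C_2(V)$ for $n=1$ and $n\ge3$, we obtain $R_6=\bar\omega R_4$. Thus $x^3\in\bar\omega R$ for $x\in R_2$, and $y^2\in\bar\omega R$ for $y\in R_3$. Hence $R$ is generated by finitely many nilpotent elements, and it is finite-dimensional.
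\end{proof}

\begin{prop}\label{Prop:rat}
The VOA $V$ is strongly rational and holomorphic.
\end{prop}

\begin{proof}
It remains to prove rationality, and it suffices to consider a finitely generated admissible module $M$. Since $V$ is $C_2$-cofinite and of CFT-type, $M$ has finite length and its composition factors are ordinary \cite{ABD,Hu}. By Proposition \ref{Prop:irr}, they are all isomorphic to $V$. Hence $1$ is not an eigenvalue of $L(0)$ on $M$, and $L(-1)$ annihilates the generalized $0$-eigenspace $M_{[0]}$. The submodule generated by $M_{[0]}$ is therefore a sum of copies of $V$. The quotient has no vector of weight $0$, so it has no composition factor and is zero.
\end{proof}

\section{Characterization of the Moonshine VOA}

In this section, we combine the results above and prove the theorems of the introduction.

\begin{thm}\label{Thm:chara}
Let $V$ be a simple VOA of CFT-type with $V_1=0$ and $c\notin\mathcal E$. The following are equivalent:
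\begin{enumerate}[{\rm(a)}]
\item $\dim V_7=\dim V_5+\dim V_2\dim V_3$;
\item $V$ satisfies {\rm(C)};
\item $V$ is strongly rational and holomorphic of central charge $24$;
\item $V$ is isomorphic to $V^\natural$.
\end{enumerate}
\end{thm}

\begin{proof}
Proposition \ref{Prop:eq} shows that (a) implies (b), and Proposition \ref{Prop:rat} shows that (b) implies (c). Under (c), the character of $V$ is $J$ by Zhu's theorem \cite{Zh}, so (a) follows from \eqref{Eq:num}. Finally, (c) implies (d) by Theorem \ref{Thm:DJJR}, and (d) implies (a) by \eqref{Eq:num}.
\end{proof}

Theorem \ref{Thm:main} follows from Proposition \ref{Prop:inj} and Theorem \ref{Thm:chara}. A VOA as in Corollary \ref{Cor:J} is of CFT-type with $V_1=0$, and it is simple because its invariant form is non-degenerate. Hence the corollary follows from \eqref{Eq:num}.

\begin{proof}[Proof of Theorem \ref{Thm:uni}]
A simple unitary VOA is of CFT-type. If $1\le c\le24$, the assertion follows from Proposition \ref{Prop:uni} and Theorem \ref{Thm:chara}. If $c<1$, we apply Proposition \ref{Prop:uni} to the tensor product of $V$ with the unitary Virasoro VOA $L(24-c,0)$. This gives $\dim V_2+1\le196884$.
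\end{proof}

We also obtain a characterization by automorphisms, for the VOAs of class $\mathcal S^6$ considered in \cite{Ma}.

\begin{cor}
Let $V$ be a simple VOA of CFT-type of central charge $24$ with $V_1=0$ and $\dim V_2>1$. If every vector of $V_6$ fixed by $\Aut V$ lies in the Virasoro subVOA, then $V\cong V^\natural$.
\end{cor}

\begin{proof}
Automorphisms preserve the invariant form, so they fix $z_6(\Omega)$. By \eqref{Eq:Ward}, the vectors $z_2(\Omega)$ and $z_4(\Omega)$ then also lie in the Virasoro subVOA. Hence (C) holds.
\end{proof}

\begin{rmk}
The $\Z_3$-orbifold $V^\sharp$ is unitary by \cite{CLS}. Its untwisted summand contributes $65664$ to $\dim V^\sharp_2$, and each twisted summand contributes $3^6\cdot90$. The total is $196884$, so the main theorem of \cite{CLS} is a special case of Theorem \ref{Thm:uni}.
\end{rmk}

\begin{rmk}
None of the following hypotheses can simply be omitted.
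\begin{enumerate}[(1)]
\item \emph{Simplicity.} Write $V^\natural=V^+\oplus V^-$ with respect to an involution, and redefine all products of two vectors of $V^-$ to be zero. The result is a non-simple VOA with character $J$.
\item \emph{The restriction on $c$ in Theorem \ref{Thm:main}.} The VOA $L(1/2,0)$ attains equality in \eqref{Eq:main}. We do not claim that all fourteen values must be excluded.
\item \emph{Unitarity in Theorem \ref{Thm:uni}.} The simple VOA $L(24/n,0)^{\otimes n}$ has central charge $24$, no vectors of weight one, and $\dim V_2=n$.
\end{enumerate}
\end{rmk}

\begin{rmk}\label{Rem:open}
Let $V$ have central charge $24$ and $V_1=0$, and assume only that $V$ is its only irreducible module. By Theorem \ref{Thm:main}, the assertion $V\cong V^\natural$ is equivalent to equality in \eqref{Eq:main}. This equality holds if $V$ is $C_2$-cofinite \cite{DJJR}, and hence, by \cite{DGRZ}, if $V$ is rational and has finitely many strong generators. We have not been able to decide it without a finiteness assumption of this kind.
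\end{rmk}

\end{document}
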